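\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amscd}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defns}[theorem]{Definitions}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notn}{Notation}

\numberwithin{equation}{section}

\title[Lagrangian planes and Poisson endomorphisms]
{Lagrangian planes, Poisson endomorphisms and a conjecture of Kontsevich}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
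The Weyl algebra $A_n$ is a deformation of the Poisson algebra of
polynomial functions on $\C^{2n}$. Kontsevich conjectured that every
smooth closed connected Lagrangian subvariety of $\C^{2n}$ with
trivial first homology is the arithmetic support of a holonomic
$A_n$-module. We show that this is false for every $n\geq 2$. There is
an explicit Lagrangian affine plane in $\C^4$ that does not contain the
arithmetic support of any non-zero finitely generated module. We also
show that, for every $n\geq 2$, there is a Poisson endomorphism that
does not lift to an endomorphism of $A_n$, so that the conjecture of
Belov-Kanel and Kontsevich on automorphisms does not extend to
endomorphisms. The obstructions are the monodromy of a cusp and the
first Painlev\'e equation. They also rule out filtered quantizations of
the plane and of the endomorphism.
\end{abstract}

\maketitle

\section{Introduction}
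\begin{notn}
We write $B_n$ for $\C[x_1,\ldots,x_n,y_1,\ldots,y_n]$ with the Poisson
bracket given by the symplectic form $\omega=\sum dy_i\wedge dx_i$, so
that $\{y_i,x_j\}=\delta_{ij}$. The Weyl algebra $A_n$ has the same
generators, with $y_i=\partial/\partial x_i$. The corresponding algebras
over a commutative ring $S$ are $B_n(S)$ and $A_n(S)$. The
\emph{order} of an element is its degree in $y_1,\ldots,y_n$. Modules
are left modules.
\end{notn}

If $F\in\C[x_1,\ldots,x_n]$ then the rule
$y_i\mapsto y_i+\partial F/\partial x_i$ defines both a Poisson
automorphism of $B_n$ and an automorphism of $A_n$. In the same way the
graph of $dF$, which is a Lagrangian subvariety of $\C^{2n}$,
corresponds to the $A_n$-module $\C[x_1,\ldots,x_n]e^F$. Jordan and
Sasom \cite{JS} studied this passage from the Poisson to the
noncommutative setting for two Poisson automorphisms of period two, and
found that the automorphisms, and the surfaces given by their
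invariants, can all be deformed. We ask whether such a passage is
always possible for the most basic deformation, that of $B_n$ to $A_n$.

Two conjectures predict that it is. Both are formulated through
reduction modulo a prime $p$, where the centre of the Weyl algebra is a
copy of the polynomial algebra. Belov-Kanel and Kontsevich \cite{BK1}
conjectured that every Poisson automorphism of $B_n$ lifts to an
automorphism of $A_n$. This holds for $n=1$, by \cite{dix,ML}, and for
tame automorphisms, by \cite{BK1}. A proof in general is proposed in the
preprint \cite{KEY}. Kontsevich \cite{kon} attached to a holonomic
module its \emph{arithmetic support}, which records the supports of its
reductions over the centre and is Lagrangian by \cite{bitoun,vdb}. He
conjectured that every smooth closed connected Lagrangian subvariety
$V$ with $H_1(V,\Z)=0$ is the arithmetic support, with multiplicity one,
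of a unique holonomic module. Applied to graphs, this would attach an
$A_n$-bimodule to every Poisson automorphism of $B_n$. The existence of
modules with prescribed arithmetic support also appears as a hypothesis
in recent work on the Dixmier conjecture \cite{KF}.

Our first example is the surface
\begin{equation}\label{L}
L=\left\{(x_1,x_2,y_1,y_2)=
\left(s^2,\;s^5,\;\tfrac32 s-\tfrac52 s^3r,\;r\right):r,s\in\C\right\}.
\end{equation}
It is a smooth closed Lagrangian subvariety of $\C^4$ and is isomorphic
to $\C^2$. We shall see, in Theorem~\ref{main}, that \emph{no non-zero
finitely generated $A_2$-module has arithmetic support contained in
$L$}, whatever multiplicity is allowed. The same is true of the product
of $L$ with a zero section, so \emph{Kontsevich's conjecture is false
for every $n\geq 2$}. Its existence statement is true for $n=1$.

This conflicts with the preprint \cite{dodd} of Dodd, which, as we
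understand it, asserts the existence of such a module for a class of
Lagrangians that includes all affine spaces. We have not located the
step there that fails. In view of the conflict, we give an elementary
proof of Theorem~\ref{main} in full. The application in \cite{dodd} to
the Picard group of $A_n$ concerns graphs of automorphisms, and its
conclusion is not refuted by our example.

Our second example is a Poisson endomorphism $\phi$ of $B_2$. By
\cite{tsu,BK2}, an endomorphism of the Weyl algebra induces a Poisson
endomorphism of the centre of almost every reduction. We shall see, in
Theorem~\ref{endo}, that \emph{$\phi$ is not induced in this way by any
endomorphism of $A_2$}, and that this remains true when further
variables are added. The map $\phi$ is not ours. Up to normalization it
is the non-invertible Poisson endomorphism that Long \cite{long}
constructed from Alp\"oge's counterexample \cite{alp} to the Jacobian
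conjecture. We verify all the properties of it that we need. What we
add is the obstruction to lifting it.

Both examples are also obstructed in the setting of \cite{JS}, provided
that the quantization is required to respect the order filtration. For
$\phi$ this means that Figure~\ref{fig} cannot be completed. Here $T_n$
is the usual quantization of $B_n$ over $\C[t]$, the vertical maps set
$t=0$ and $t=\lambda\neq0$, and $\Phi$ is to send each generator to an
element of the same order as its image under $\phi$.
\begin{figure}[h]
\[
\begin{CD}
B_n @>\phi>> B_n\\
@AAA @AAA\\
T_n @>\Phi>> T_n\\
@VVV @VVV\\
A_n @>\Phi_\lambda>> A_n
\end{CD}
\]
\caption{Quantization and deformation of an endomorphism}\label{fig}
\end{figure}

The individual ingredients are classical. That the conormal variety of
a cuspidal curve cannot by itself be a characteristic variety is
familiar from Kashiwara's index theorem. The reduction of the equation
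$[U,V]=1$, for operators of orders three and two, to the first
Painlev\'e equation is the simplest case of the string equation
\cite{douglas}. The new observation behind Theorem~\ref{main} is that
the conormal variety of a cusp can be the limit at infinity of a smooth
Lagrangian plane.

The definitions are collected in Section~\ref{defs} and the two examples
are constructed in Section~\ref{examples}. Section~\ref{filtrations}
contains two lemmas that transfer information from characteristic $p$
to symbols in characteristic zero. These are applied to the plane in
Section~\ref{plane} and to the endomorphism in Section~\ref{painleve}.
We do not decide the conjecture of Belov-Kanel and Kontsevich for
automorphisms, although Corollary~\ref{knot} shows that it would fail if
$L$ could be straightened by a Poisson automorphism.

\section{Quantization, deformation and reduction modulo $p$}\label{defs}
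Let $T_n$ be the $\C[t]$-algebra generated by commuting elements $x_i$
and commuting elements $y_i$ with $y_ix_j-x_jy_i=\delta_{ij}t$. Then
$T_n/tT_n=B_n$ and, for $\lambda\neq0$, there is an isomorphism
$T_n/(t-\lambda)T_n\simeq A_n$ that rescales the $y_i$. In the
terminology of \cite{JS}, $T_n$ is a quantization of $B_n$ and $A_n$ is
a deformation.

We filter these algebras by order, with $t$ of order $0$, and write
$\sigma(g)$ for the principal symbol of $g$. Thus
$\gr A_n=\gr B_n=B_n$ and $\gr T_n=B_n[t]$. A filtration of a module is
\emph{good} if it is exhaustive and bounded below and the associated
graded module is finitely generated. For a finitely generated
$A_n$-module $M$ with a good filtration, the support of $\gr M$ is the
characteristic variety $\Ch M$.

\begin{defns}\label{filtered}
(i) A \emph{filtered quantization} of a closed subvariety $V$ of
$\C^{2n}$ is a $T_n$-module $\M$ with a good filtration such that
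$\gr\M$ is torsion-free over $\C[t]$ and $\M/t\M$ is non-zero with
support contained in $V$.

(ii) A \emph{filtered quantization} of a Poisson endomorphism $\phi$ of
$B_n$ is a $\C[t]$-endomorphism $\Phi$ of $T_n$ that induces $\phi$ and
is such that $\Phi(z)$ and $\phi(z)$ have the same order for each
generator $z=x_i,y_i$.
\end{defns}

Let $S$ be a finitely generated subring of $\C$ and let $\m$ be a
maximal ideal of $S$. Then $k=S/\m$ is a finite field, of characteristic
$p$, say, and the centre of $A_n(k)$ is the polynomial algebra on the
elements $x_i^p$ and $y_i^p$. For
$g=\sum c_{IJ}x^Iy^J\in B_n(S)$, let
\[
g^{[p]}=\sum \ov{c}_{IJ}^{\,p}\,x^{pI}y^{pJ}\in A_n(k).
\]
The map $g\mapsto g^{[p]}$ is a ring homomorphism onto the centre. We
say that a statement holds for a \emph{dense set of reductions} if the
set of those $\m$ for which it holds is Zariski dense in $\Spec S$. This
is unaffected by inverting a non-zero element of $S$.

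\begin{defns}\label{arith}
(i) A finitely generated $A_n$-module $M$ has \emph{arithmetic support
in} $V$ if there are a ring $S$ as above, generators
$g_1,\ldots,g_m\in B_n(S)$ of the ideal of $V$, and a finitely generated
$A_n(S)$-module $M_S$ with $\C\otimes_SM_S\simeq M$, such that, for a
dense set of reductions, all the $g_j^{[p]}$ act nilpotently on
$M_k=k\otimes_SM_S$.

(ii) An endomorphism $\Phi$ of $A_n$ is a \emph{lift} of a Poisson
endomorphism $\phi$ of $B_n$ if both are defined over some $S$ and, for
a dense set of reductions, $\Phi(z)^p=\phi(z)^{[p]}$ in $A_n(k)$ for
each generator $z=x_i,y_i$.
\end{defns}

\begin{rmk}
In \cite{kon}, to say that $M$ has arithmetic support $V$ is to require
that the support of $M_k$ over the centre is equal to the Frobenius
twist of $V$ for all $\m$ in a dense open set. This implies the
condition in Definitions~\ref{arith}(i), so our negative results apply
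to that definition.

If that condition holds, and $g\in B_n(S)$ is any polynomial vanishing
on $V$, then $cg\in\sum B_n(S)g_j$ for some non-zero $c\in S$. Hence
$g^{[p]}$ also acts nilpotently on $M_k$ for a dense set of reductions.
\end{rmk}

\begin{example}\label{tame}
Let $F\in\C[x_1,\ldots,x_n]$ and $F_i=\partial F/\partial x_i$. In
characteristic $p$ we have $(y_i+F_i)^p=y_i^p+F_i^{[p]}$. Therefore the
automorphism $y_i\mapsto y_i+F_i$ of $A_n$ is a lift of the Poisson
automorphism given by the same formula, and $\C[x_1,\ldots,x_n]e^F$ has
arithmetic support in the graph of $dF$. The same formula on $T_n$, and
the module $\C[t,x_1,\ldots,x_n]e^{F/t}$, are filtered quantizations.
These Poisson automorphisms and the affine symplectic ones generate the
\emph{tame} group. Every element of that group has a lift which is an
automorphism of $A_n$, see \cite{BK1}.
\end{example}

\section{The Lagrangian plane and the Poisson endomorphism}\label{examples}
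\begin{example}\label{exL}
Let $L$ be as in \eqref{L}. For $n\geq2$, let $L_n$ be the product of
$L$ with the subspace $y_3=\cdots=y_n=0$ of $\C^{2n-4}$.
\end{example}

\begin{prop}\label{propL}
{\rm(i)} There are polynomial coordinates on $\C^4$ in which $L$ is a
coordinate plane. In particular $L$ is closed and $L_n\simeq\C^n$.

{\rm(ii)} $L_n$ is Lagrangian.

{\rm(iii)} The polynomials
\[
f=x_2^2-x_1^5\quad\text{and}\quad g=4y_1^2-x_1(3-5x_1y_2)^2
\]
vanish on $L$. Their symbols are $\sigma(f)=f$ and
$\sigma(g)=4y_1^2-25x_1^3y_2^2$.
\end{prop}
\begin{proof}
(i) Define $v_1,v_2\in B_2$ by
\[
\begin{pmatrix}9v_1\\ v_2\end{pmatrix}=
\begin{pmatrix}3+5x_1y_2&25y_2^2\\-x_1^2&3-5x_1y_2\end{pmatrix}
\begin{pmatrix}2y_1\\x_2\end{pmatrix}.
\]
The matrix, a variant of that of Cohn \cite{cohn}, has entries in
$\C[x_1,y_2]$ and determinant $9$. Hence $x_1-v_1^2$, $v_2$, $v_1$ and
$y_2$ generate $B_2$. At the point of $L$ with parameters $r,s$ we have
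$2y_1=s(3-5x_1y_2)$ and $x_2=sx_1^2$, so these four generators take the
values $0$, $0$, $s$ and $r$.

(ii) On $L$,
\[
y_1\,dx_1+y_2\,dx_2=(3s^2-5s^4r)\,ds+5s^4r\,ds=d(s^3),
\]
so $\omega$ vanishes on $L$, and hence on $L_n$.

(iii) This is immediate from \eqref{L}.
\end{proof}

\begin{example}\label{exphi}
In $B_2[x_1^{-1}]$, let $u=x_1^{-1}$ and
\begin{gather*}
z=3x_1^2y_1+(2-6x_1x_2)y_2-9x_2^2,\qquad w=x_2-\tfrac13x_1z,\qquad W=u+w,\\
R=2x_1-3x_1^2x_2,\qquad Q=2u+4W-3RW^2,\qquad P=uW+W^2-RW^3,\\
H=\tfrac14W^4+\tfrac12uW^3-\tfrac3{10}RW^5,\qquad
J=\tfrac5{12}u^4-\tfrac2{15}Ru^5,\qquad D=H-J-\tfrac13u^2y_2.
\end{gather*}
For $n\geq2$, let $\phi$ be given by
\[
\phi(x_1)=R,\qquad\phi(y_1)=D,\qquad\phi(x_2)=Q,\qquad\phi(y_2)=\tfrac12P,
\]
with $\phi(x_i)=x_i$ and $\phi(y_i)=y_i$ for $i\geq3$. As functions of
$x_1$, $w$ and $z$, the elements $P$, $Q$ and $R$ are the components of
the map in \cite{alp}, and their completion by a fourth element is due
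to Long \cite{long}.
\end{example}

\begin{prop}\label{propphi}
{\rm(i)} $P$, $Q$ and $D$ belong to $B_2$.

{\rm(ii)} $\phi$ is a Poisson endomorphism of $B_n$.

{\rm(iii)} $R$, $Q$ and $P$ have orders $0$, $2$ and $3$ respectively.
\end{prop}
\begin{proof}
(i) Let $a=x_1w$ and $b=x_1^2z$. Then $W=u(1+a)$ and $uR=2-3a-b$.
Therefore, in $B_2$,
\begin{align*}
x_1Q&=2+4(1+a)-3(2-3a-b)(1+a)^2\equiv0\bmod x_1,\\
x_1^2P&=(1+a)+(1+a)^2-(2-3a-b)(1+a)^3\equiv0\bmod x_1^2,
\end{align*}
so $P,Q\in B_2$. Also $x_1^4J=\frac3{20}+\frac25a+\frac2{15}b$ and
\begin{align*}
x_1^4H&=\tfrac14(1+a)^4+\tfrac12(1+a)^3-\tfrac3{10}(2-3a-b)(1+a)^5\\
&\equiv\tfrac3{20}+\tfrac25a+\tfrac32a^2+\tfrac92a^3+\tfrac3{10}b+\tfrac32ab
\bmod x_1^4.
\end{align*}
Hence $6x_1^2D\in B_2$ and
\[
6x_1^2D\equiv 9w^2+z-2y_2+9x_1w(3w^2+z)\bmod x_1^2.
\]
Modulo $x_1^2$ we have $9w^2\equiv9x_2^2-6x_1x_2z$,
$z\equiv2y_2-6x_1x_2y_2-9x_2^2$ and $x_1w\equiv x_1x_2$. It follows that
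\[
6x_1^2D\equiv3x_1x_2(z-2y_2+9x_2^2)\equiv0\bmod x_1^2.
\]
Thus $D\in B_2$.

(ii) We have $x_1=u^{-1}$, $x_2=\frac23u-\frac13Ru^2$ and
$z=5u^2-Ru^3-3uW$. Let
\begin{align*}
G_1&=-u^3+\tfrac5{12}Ru^4-\tfrac1{15}R^2u^5,\\
G_2&=u(W^2-RW^3)+\tfrac23W^3-\tfrac54RW^4+\tfrac35R^2W^5.
\end{align*}
Then
\begin{align*}
y_1\,dx_1+y_2\,dx_2&=-\tfrac13(z+9x_2^2)\,du-\tfrac13u^2y_2\,dR\\
&=uW\,du+dG_1-(J+\tfrac13u^2y_2)\,dR
\end{align*}
and
\begin{align*}
\tfrac12P\,dQ&=P\left(du+(2-3RW)\,dW-\tfrac32W^2\,dR\right)\\
&=uW\,du+dG_2-H\,dR.
\end{align*}
Subtracting,
\[
y_1\,dx_1+y_2\,dx_2=D\,dR+\tfrac12P\,dQ+d(G_1-G_2).
\]
Therefore $\phi$ preserves $\omega$, and so it preserves the Poisson
bracket.

(iii) This follows from the definitions, because $W$ has order $1$ and
$R$ is a non-zero element of order $0$.
\end{proof}

\section{Filtrations}\label{filtrations}
We shall use generic freeness \cite[Theorem 14.4]{eis}: if $S$ is a
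Noetherian domain and $G$ is a finitely generated module over a finitely
generated commutative $S$-algebra, then $G$ becomes free over $S$ once a
suitable non-zero element of $S$ has been inverted. The first lemma is a
simple case of the relation between arithmetic supports and
characteristic varieties, for which see \cite{kon,bitoun}.

\begin{lemma}\label{symbols}
Let $M$ be an $A_n$-module with arithmetic support in $V$ and let
$0\neq h\in B_n(\Z)$ vanish on $V$. Then $\sigma(h)$ vanishes on
$\Ch M$.
\end{lemma}
\begin{proof}
Let $S$ and $M_S$ be as in Definitions~\ref{arith}(i). Give $M_S$ a good
filtration and let $G=\gr M_S$, a finitely generated $B_n(S)$-module.
After inverting an element of $S$, we may assume that $G$ and
$G[\sigma(h)^{-1}]$ are free over $S$, and that $\sigma(h)$ is non-zero
modulo every $\m$. The homogeneous components of $G$ are then flat over
$S$. Hence the induced filtrations of $M$ and $M_k$ have associated
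graded modules $\C\otimes_SG$ and $k\otimes_SG$.

For a dense set of reductions, some power of $h^{[p]}$ annihilates
$M_k$. The symbol of $h^{[p]}$ is $\sigma(h)^p$, so some power of
$\sigma(h)$ annihilates $k\otimes_SG$, and
$k\otimes_SG[\sigma(h)^{-1}]=0$. A free $S$-module with a zero reduction
is zero. Thus $G[\sigma(h)^{-1}]=0$, and $\sigma(h)$ acts nilpotently on
$\gr M$.
\end{proof}

\begin{lemma}\label{orders}
Let $\psi$ be a Poisson endomorphism of $B_n$ that has a lift or a
filtered quantization. Then there is an endomorphism $\Psi$ of $A_n$
such that $\Psi(x_i)$ has the order of $\psi(x_i)$, and $\Psi(y_i)$ has
the order of $\psi(y_i)$, for all $i$.
\end{lemma}
\begin{proof}
Suppose that $\Psi$ is a lift and let $z$ be a generator. Choose a
reduction for which $\Psi(z)^p=\psi(z)^{[p]}$ and the symbols of
$\Psi(z)$ and $\psi(z)$ remain non-zero. As $\gr A_n(k)$ is a domain,
the two sides have orders equal to $p$ times those of $\Psi(z)$ and
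$\psi(z)$. So these orders agree.

Given instead a filtered quantization, specialize $t$ to a value
$\lambda\neq0$ at which none of the symbols of the images of the
generators vanishes.
\end{proof}

\section{The obstruction for the Lagrangian plane}\label{plane}
Let $f$ and $g$ be as in Proposition~\ref{propL} and let $\Gamma$ be the
common zero set of $\sigma(f)$ and $\sigma(g)$ in $\C^4$. A module with
characteristic variety in $\Gamma$ lives on the cuspidal curve $f=0$,
which is a double cover of the $x_1$-line, and yet its direct image on
that line has no singularity. We begin by showing algebraically that
this is impossible.

\begin{prop}\label{cusp}
Let $M$ be an $A_2$-module that is finitely generated over the
commutative subalgebra $\C[x_1,y_2]$ and on which $f=x_2^2-x_1^5$ acts
locally nilpotently. Then $M=0$.
\end{prop}
\begin{proof}
Suppose that $M\neq0$ and let $N=M[x_1^{-1}]$. If $N$ were zero then a
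power of $x_1$ would annihilate $M$, contrary to the simplicity of
$A_2$. So $N\neq0$, and $E:=\{e\in N:fe=0\}$ is non-zero. On $N$, the
operator $x_2^2=x_1^5+f$ is the sum of an invertible operator and a
commuting locally nilpotent one. Hence $x_2$ is invertible on $N$.

Let $\eta=y_2(2x_2)^{-1}$, acting on $N$. Then $[\eta,f]=1$. As $f$ is
locally nilpotent, the usual induction on the power of $f$ that
annihilates an element gives $N=\bigoplus_{j\geq0}\eta^jE$. Since
$\eta N=y_2N$,
\begin{equation}\label{split}
N=E\oplus y_2N.
\end{equation}
Let $\theta=y_1+5x_1^4\eta$. Then $[\theta,f]=0$, so $E$ is stable under
$\theta$ as well as under $x_1^{\pm1}$ and $x_2$. We have
$[\theta,x_1]=1$ and $[\theta,x_2]=5x_1^4(2x_2)^{-1}$. On $E$, where
$x_2^2=x_1^5$, the second relation becomes
\begin{equation}\label{half}
[\theta,x_2]=\tfrac52x_1^{-1}x_2.
\end{equation}

Now let $\ov M=M/y_2M$. This is a module over the first Weyl algebra on
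$x_1$ and $y_1$, and it is finitely generated over $\C[x_1]$. Its
$\C[x_1]$-torsion is a finite-dimensional submodule and so is zero.
Hence $\ov M$ is free over $\C[x_1]$. Solving a linear differential
system in power series, we obtain a basis of $\C[[x_1]]\otimes\ov M$
that is annihilated by $y_1$.

By \eqref{split}, the natural map
$E\rightarrow N/y_2N=\ov M[x_1^{-1}]$ is an isomorphism of
$\C[x_1^{\pm1}]$-modules. It takes $\theta$ to $y_1$, because
$(\theta-y_1)N\subseteq y_2N$. Thus $\C((x_1))\otimes E$ has a basis
annihilated by $\theta$. By \eqref{half}, each entry $c\in\C((x_1))$ of
the matrix of $x_2$ in this basis satisfies
\[
x_1\frac{dc}{dx_1}=\tfrac52c.
\]
The only Laurent series solution is $c=0$. So $x_2$ acts as zero on the
non-zero module $E$, which contradicts its invertibility.
\end{proof}

\begin{theorem}\label{main}
Let $n\geq2$. No non-zero finitely generated $A_n$-module has arithmetic
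support in the smooth closed Lagrangian subvariety $L_n\simeq\C^n$ of
$\C^{2n}$. In particular, Kontsevich's conjecture is false for all
$n\geq2$.
\end{theorem}
\begin{proof}
Let $M$ have arithmetic support in $L_n$ and give it a good filtration.
By Proposition~\ref{propL}(iii) and Lemma~\ref{symbols}, the elements
\[
x_2^2-x_1^5,\qquad 4y_1^2-25x_1^3y_2^2,\qquad y_3,\ldots,y_n
\]
act nilpotently on $\gr M$. The first has order $0$ and the filtration
is bounded below, so $f$ acts locally nilpotently on $M$.

Let $C=\C[x_1,y_2,x_3,\ldots,x_n]$, which is a commutative subalgebra of
$A_n$ and also a graded subalgebra of $B_n$. The displayed elements are
monic in $x_2,y_1,y_3,\ldots,y_n$ respectively, with coefficients in
$C$. Therefore $\gr M$ is finitely generated over $C$, and so is $M$.

The $A_2$-module $M/\sum_{i\geq3}x_iM$ now satisfies the hypotheses of
Proposition~\ref{cusp} and is zero. By Nakayama's lemma, $M$ is
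annihilated by a non-zero element of $C$. As $A_n$ is simple, $M=0$.
\end{proof}

\begin{cor}\label{knot}
Let $n\geq2$ and let $\psi$ be a Poisson automorphism of $B_n$ such that
$\psi(y_1),\ldots,\psi(y_n)$ generate the ideal of $L_n$. Then no
automorphism of $A_n$ is a lift of $\psi$. In particular, no tame
symplectic automorphism takes $L_n$ to a linear subspace.
\end{cor}
\begin{proof}
Suppose that an automorphism $\Psi$ is a lift and let
$M=A_n/\sum A_n\Psi(y_i)$, which is non-zero. For a dense set of
reductions, the central elements $\psi(y_i)^{[p]}=\Psi(y_i)^p$
annihilate $M_k$. This contradicts Theorem~\ref{main}. The last
statement follows from Example~\ref{tame}, as the symplectic group is
transitive on linear Lagrangian subspaces.
\end{proof}

In a filtered quantization the cusp may move with $t$, so we need a form
of the argument that is stable under perturbation. We use three standard
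facts about coherent $\mathcal D$-modules, see \cite{kas}. The
characteristic variety is involutive. A module whose characteristic
variety is the conormal bundle of a smooth subvariety is the direct
image of a vector bundle with flat connection on that subvariety.
Finally, let $M$ be a module with a good filtration on a bidisc, and
suppose that the projection $\pi(x_1,x_2)=x_1$ is proper on the support
of $M$. Then the cohomology modules of the direct image $\pi_+M$ are
coherent, and their characteristic varieties lie in
\begin{equation}\label{direct}
\{(x_1,y_1):(x_1,x_2,y_1,0)\in\Ch M\text{ for some }x_2\}.
\end{equation}

\begin{theorem}\label{filteredL}
The Lagrangian plane $L$ has no filtered quantization.
\end{theorem}
\begin{proof}
Suppose that $\M$ is one. Let $M_\lambda=\M/(t-\lambda)\M$, let
$\Sigma\subseteq\C\times\C^4$ be the support of $\gr\M$, and let
$\Sigma_\lambda$ be its fibre at $t=\lambda$. As $\gr\M$ is torsion-free
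over $\C[t]$, we have $\gr M_\lambda=\gr\M/(t-\lambda)\gr\M$, and $t$ is
non-constant on each irreducible component of $\Sigma$. Thus
$\Sigma_\lambda=\Ch M_\lambda$ for $\lambda\neq0$. Powers of $f$ and $g$
annihilate $M_0\neq0$, so $\emptyset\neq\Sigma_0\subseteq\Gamma$.

Choose $\rho\geq2$ so large that $\Sigma_0$ has a point over the bidisc
$U=\{|x_1|<\rho,\ |x_2|<\rho^3\}$. The compact sets
\[
\{x\in\ov U,\ y=(1,0)\}\quad\text{and}\quad
\{x\in\ov U,\ |f(x)|\geq1,\ y=0\}
\]
do not meet $\Gamma$. Hence they do not meet $\Sigma_\lambda$ for small
$\lambda$. Since $t$ is an open map on $\Sigma$, the fibre
$\Sigma_\lambda$ also has a point over $U$ for small $\lambda$. Fix such
a $\lambda\neq0$. Let $M$ be the analytic $\mathcal D$-module on $U$
determined by $M_\lambda$, and let $Z\neq\emptyset$ be its support.

We have $|f|<1$ on $Z$, whereas $|f|\geq\rho^6-\rho^5>1$ on the part
$|x_2|=\rho^3$ of $\ov U$. So $\pi$ maps $Z$ properly, and hence
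finitely, to the disc $\Delta=\{|x_1|<\rho\}$. The conic set $\Ch M$
contains no non-zero covector with $y_2=0$. By \eqref{direct},
$H^0\pi_+M$ is therefore a vector bundle with connection on the whole of
$\Delta$. Its monodromy round any circle is the identity.

The fibres of $\Ch M$ over points of $Z$ have dimension at most one. By
involutivity, $Z$ is a curve with no isolated points and $\Ch M$ is its
conormal variety. Choose a circle $|x_1|=\rho'$, with $1<\rho'<\rho$,
over which $Z$ is smooth and $\pi$ is a covering. Near this circle,
$H^0\pi_+M$ is the direct image, under the covering, of a non-zero
vector bundle with connection. Its monodromy permutes the summands
belonging to the sheets.

No sheet is fixed. Indeed, a fixed sheet would give a continuous
function $x_2$ on the circle with $|x_2^2-x_1^5|<1<|x_1^5|$, and then
$x_2^2$ would have winding number $5$. Thus the monodromy has trace
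zero, which is impossible for the identity of a non-zero vector space.
\end{proof}

\begin{rmk}
It is possible to see what goes wrong with the natural candidate for a
module on $L$. Let $A_2$ act on $N=\C[s,y_1,y_2]$, with $y_i$ acting by
multiplication, $x_1$ as $s^2-\partial/\partial y_1$ and $x_2$ as
$s^5-\partial/\partial y_2$. Let
\[
h=s(3s-2y_1-5s^3y_2)\quad\text{and}\quad\nabla=\partial/\partial s+h.
\]
Then $\nabla$ commutes with $A_2$, and $N/\nabla N$ is a non-zero module
generated by $1$ and $s$. In characteristic $p>5$, the operators
$x_1^p$, $x_2^p$ and $\nabla^p$ on $N$ are multiplication by $s^{2p}$,
$s^{5p}$ and $h^p$. Hence $N/\nabla N$ has arithmetic support in the
union of $L$ and the plane $x_1=x_2=0$, these corresponding to the two
factors of $h$. Theorem~\ref{main} shows that the second plane cannot be
discarded. By contrast, the theorem of D'Agnolo and Schapira \cite{DS}
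gives a formal quantization of $L$ alone, so the obstruction is not
visible in formal power series in $t$.
\end{rmk}

\begin{rmk}
The dimension in Theorem~\ref{main} is least possible. A smooth closed
connected curve in $\C^2$ with trivial first homology is isomorphic to
$\C$. By the theorem of Abhyankar and Moh \cite{AM} it is the image of a
line under an automorphism, which can be taken to be Poisson and is
tame. The construction in the proof of Corollary~\ref{knot} then gives
the required module.
\end{rmk}

\section{The obstruction for the Poisson endomorphism}\label{painleve}
In this section $K$ is an algebraically closed field of characteristic
zero and $E$ is an algebraic closure of a rational function field in one
variable over $K$. The field of constants of any non-zero $K$-derivation
of $E$ is $K$. The next two lemmas are classical, and we include their
short proofs.

\begin{lemma}\label{PI}
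Let $\kappa,\mu\in K$ with $\mu\neq0$. The first Painlev\'e equation
\begin{equation}\label{eqPI}
v''+3v^2+\kappa v=\mu\tau,
\end{equation}
where $v'=dv/d\tau$, has no solution that is algebraic over $K(\tau)$.
\end{lemma}
\begin{proof}
Let $v$ be such a solution. Consider a Puiseux expansion
$v=\sum c_j(\tau-\tau_0)^j$ at a point $\tau_0\in K$, with least
exponent $e$. Suppose that a non-integral exponent occurs, and let $r$
be the least one.

If $e\geq0$ then the coefficient of $(\tau-\tau_0)^{r-2}$ in
\eqref{eqPI} gives $r(r-1)c_r=0$, which is impossible. If $e<0$ then the
leading terms of $v''$ and $3v^2$ must cancel, so $e=-2$ and $c_e=-2$.
The coefficient of $(\tau-\tau_0)^{r-2}$ now gives $(r(r-1)-12)c_r=0$.
So $r$ is $4$ or $-3$, which is again impossible.

Thus $K(\tau,v)$ is unramified over $K(\tau)$ away from infinity. By the
Riemann--Hurwitz formula, $v\in K(\tau)$. If $v$ has a pole at infinity
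then the left side of \eqref{eqPI} has a pole there of order at least
two, and otherwise it has no pole there. The right side has a simple
pole, a contradiction.
\end{proof}

\begin{lemma}\label{string}
Let $\delta$ be a non-zero $K$-derivation of $E$, and let $U$ and $V$ be
elements of the skew polynomial ring $E[\delta]$ of orders $3$ and $2$.
Then $[U,V]$ is not a non-zero element of $K$.
\end{lemma}
\begin{proof}
Suppose that $[U,V]=c\in K\backslash\{0\}$. Multiplying $\delta$ by a
square root of the leading coefficient of $V$, we may assume that $V$ is
monic. Applying an automorphism of $E[\delta]$ of the form
$\delta\mapsto\delta+e$, with $e\in E$, we may assume that
$V=\delta^2+v$ for some $v\in E$. Write $v'$ for $\delta(v)$ and let
$U_0=\delta^3+\frac32v\delta+\frac34v'$. Then
\[
[U_0,V]=\tfrac14v'''+\tfrac32vv'\quad\text{and}\quad[\delta,V]=v'.
\]

If $X$ has order $m$ and leading coefficient $a$, then the coefficient
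of $\delta^{m+1}$ in $[X,V]$ is $-2a'$. So $a\in K$ whenever
$[X,V]\in E$. Applying this four times, we obtain
\[
U=k_3U_0+k_2V+k_1\delta+k_0
\]
with each $k_i\in K$ and $k_3\neq0$. It follows that
\[
\tau:=c^{-1}\left(\tfrac14k_3v''+\tfrac34k_3v^2+k_1v\right)
\]
satisfies $\tau'=1$. Hence $\tau$ is transcendental over $K$, the field
$E$ is algebraic over $K(\tau)$, and $\delta=d/d\tau$. The definition of
$\tau$ is now \eqref{eqPI}, with $\kappa=4k_1/k_3$ and $\mu=4c/k_3$.
This contradicts Lemma~\ref{PI}.
\end{proof}

\begin{theorem}\label{endo}
Let $n\geq2$. The Poisson endomorphism $\phi$ of $B_n$ in
Example~\ref{exphi} has no lift to an endomorphism of $A_n$ and has no
filtered quantization.
\end{theorem}
\begin{proof}
Suppose otherwise. By Lemma~\ref{orders} and
Proposition~\ref{propphi}(iii), there is an endomorphism $\Psi$ of $A_n$
such that $U=\Psi(y_2)$ and $V=\Psi(x_2)$ have orders $3$ and $2$, while
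$f_i=\Psi(x_i)$ has order $0$ for every $i\neq2$. As $A_n$ is simple,
$\Psi$ is injective. So the $f_i$ are algebraically independent elements
of $F=\C(x_1,\ldots,x_n)$.

Choose $f_2\in F$ so that $f_1,\ldots,f_n$ is a transcendence basis, and
let $\delta_1,\ldots,\delta_n$ be the commuting derivations of $F$ with
$\delta_i(f_j)=\delta_{ij}$. Then
$A_n\subseteq F[\delta_1,\ldots,\delta_n]$, and this inclusion preserves
orders. Taking the commutator with $f_i$ acts on this ring as formal
differentiation with respect to $\delta_i$. Since $U$ and $V$ commute
with $f_i$ for all $i\neq2$, they belong to $F[\delta_2]$.

Let $E$ be an algebraic closure of $F$ and let $K$ be the algebraic
closure in $E$ of $\C(f_i:i\neq2)$. Then $\delta_2$ extends to a
non-zero $K$-derivation of $E$, and $[U,V]=1$ contradicts
Lemma~\ref{string}.
\end{proof}

\begin{rmk}
The same obstruction occurs for the first of the two examples in
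\cite{JS}, namely the Poisson algebra $B=\C[x^{\pm1},y]$, with
$\{x,y\}=x$, and its deformation
$V(\mathfrak g)=\C[x^{\pm1},y:xy-yx=x]$. Substitute $R=1$, $u=x$ and
$W=-x^{-2}y$ in the formulae for $P$ and $Q$. This gives elements of
$B$, of degrees $3$ and $2$ in $y$, with $\{P,Q\}=2$. As
$V(\mathfrak g)$ embeds in $\C(x)[d/dx]$, with $y=-x\,d/dx$,
Lemma~\ref{string} shows that it has no elements of these degrees whose
commutator is a non-zero scalar. The difference is the term $v''$ in
\eqref{eqPI}. It is absent from the Poisson calculation, and without it
the equation does have algebraic solutions.
\end{rmk}

\begin{rmk}
Some questions remain. The element $W$ satisfies
$RW^3-2W^2+QW-2P=0$, and the three roots of this equation give three
preimages of a general point. So $\phi$ is not an automorphism, and
Theorem~\ref{endo} does not decide the conjecture of Belov-Kanel and
Kontsevich. We have not shown that $L$ cannot be straightened by a wild
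Poisson automorphism. By Corollary~\ref{knot}, either it cannot, or
there is a Poisson automorphism of $B_2$ that does not lift to an
automorphism of $A_2$. Nor have we excluded quantizations of $L$ or
$\phi$ over $\C[t]$ that do not respect the order filtration.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{AM} S. S. Abhyankar and T. T. Moh, \emph{Embeddings of the line
in the plane}, J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem{alp} L. Alp\"oge, announcement of a counterexample to the
Jacobian conjecture in dimension three, July 2026.

\bibitem{BK1} A. Belov-Kanel and M. Kontsevich, \emph{Automorphisms of
the Weyl algebra}, Lett. Math. Phys. \textbf{74} (2005), 181--199.

\bibitem{BK2} A. Belov-Kanel and M. Kontsevich, \emph{The Jacobian
conjecture is stably equivalent to the Dixmier conjecture}, Mosc. Math.
J. \textbf{7} (2007), 209--218.

\bibitem{bitoun} T. Bitoun, \emph{On the $p$-supports of a holonomic
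$\mathcal D$-module}, Invent. Math. \textbf{215} (2019), 779--818.

\bibitem{cohn} P. M. Cohn, \emph{On the structure of the $GL_2$ of a
ring}, Publ. Math. IH\'ES \textbf{30} (1966), 5--53.

\bibitem{DS} A. D'Agnolo and P. Schapira, \emph{Quantization of complex
Lagrangian submanifolds}, Adv. Math. \textbf{213} (2007), 358--379.

\bibitem{dix} J. Dixmier, \emph{Sur les alg\`ebres de Weyl}, Bull. Soc.
Math. France \textbf{96} (1968), 209--242.

\bibitem{dodd} C. Dodd, \emph{The $p$-cycle of holonomic $D$-modules and
quantization of exact algebraic Lagrangians}, arXiv:1510.05734.

\bibitem{douglas} M. R. Douglas, \emph{Strings in less than one
dimension and the generalized KdV hierarchies}, Phys. Lett. B
\textbf{238} (1990), 176--180.

\bibitem{eis} D. Eisenbud, \emph{Commutative algebra with a view toward
algebraic geometry}, Springer, 1995.

\bibitem{JS} D. A. Jordan and N. Sasom, \emph{Reversible skew Laurent
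polynomial rings and deformations of Poisson automorphisms}, J. Algebra
Appl. \textbf{8} (2009), 733--757.

\bibitem{KEY} A. Kanel-Belov, A. Elishev and J.-T. Yu, \emph{Augmented
polynomial symplectomorphisms and quantization}, arXiv:1812.02859.

\bibitem{KF} A. Kanel-Belov and T. Fedorov, \emph{The generalized
Dixmier conjecture and the two-dimensional Jacobian conjecture},
arXiv:2610.33919.

\bibitem{kas} M. Kashiwara, \emph{$D$-modules and microlocal calculus},
Transl. Math. Monogr. 217, Amer. Math. Soc., 2003.

\bibitem{kon} M. Kontsevich, \emph{Holonomic $\mathcal D$-modules and
positive characteristic}, Jpn. J. Math. \textbf{4} (2009), 1--25.

\bibitem{long} C. D. Long, \emph{An explicit counterexample to the
rank-two Poisson conjecture}, preprint, 2026.

\bibitem{ML} L. Makar-Limanov, \emph{On automorphisms of Weyl algebra},
Bull. Soc. Math. France \textbf{112} (1984), 359--363.

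\bibitem{tsu} Y. Tsuchimoto, \emph{Endomorphisms of Weyl algebra and
$p$-curvatures}, Osaka J. Math. \textbf{42} (2005), 435--452.

\bibitem{vdb} M. Van den Bergh, \emph{On involutivity of $p$-support},
Int. Math. Res. Not. (2015), 6295--6304.
\end{thebibliography}
\end{document}
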